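\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\Ent{\mathbf{H}}
\def\Inf{\mathbf{I}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Roth's theorem and sparse difference sets]{Roth's theorem with common difference in a sparse difference set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen Roth's theorem by requiring the common difference of the
progression to lie in $S-S$, where $S$ is an arbitrary set whose density may be
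almost polynomially small. If $A,S\subseteq\{1,\dots,N\}$ have densities
$\alpha$ and $\sigma$, then $A$ contains such a progression as soon as
$\log^5(3/\alpha)\log(3/\sigma)\leq c\log N/(\log\log N)^4$.
For example, when $\alpha\geq 1/\log N$ it suffices that
$|S|\geq N^{1-c/(\log\log N)^9}$. The power of $\log(3/\sigma)$ in this condition is best
possible, and the exponent $5$ cannot be lowered below $1$.
\end{abstract}
\maketitle

\section{Introduction}

Write $[N]:=\{1,\dots,N\}$, and call a progression $x,x+e,x+2e$
\emph{non-trivial} if $e\neq 0$. Roth \cite{roth} proved that $r_3(N)$, the
maximal size of a subset of $[N]$ with no non-trivial progression, is $o(N)$.
Croot and Sisask \cite{cs-roth} found a short proof that gives
$r_3(N)\ll N/\log_*N$. We now know that
$r_3(N)\leq N\exp(-(\log N)^{\beta-o(1)})$ for some $\beta>0$. Kelley and Meka
\cite{km} obtained $\beta=1/12$, Bloom and Sisask \cite{bs2} $\beta=1/9$, and
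Raghavan \cite{rag} $\beta=1/6$, while Behrend's example \cite{behrend} forces
$\beta\leq 1/2$.

Here we improve Roth's theorem in another direction: we keep a quasipolynomial
dependence on the density, and confine the common difference to a prescribed
difference set.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $N$ be
sufficiently large, and let $A,S\subseteq[N]$ be non-empty, with $|A|=\alpha N$ and
$|S|=\sigma N$. If
\begin{equation}\label{hyp}
\log^5(3/\alpha)\,\log(3/\sigma)\ \leq\ \frac{c\log N}{(\log\log N)^4},
\end{equation}
then $A$ contains a non-trivial three term progression whose common difference
lies in $S-S$.
\end{theorem}

Thus a set of density $\gg 1/\log N$, such as the primes, has a progression with
difference in $S-S$ for \emph{every} $S\subseteq [N]$ of size at least
$N^{1-c'/(\log\log N)^9}$. The case $S=[N]$ is Roth's theorem, with
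\[
r_3(N)\leq N\exp\bigl(-c'(\log N)^{1/5}(\log\log N)^{-4/5}\bigr).
\]
This is only a by-product, and we do not claim that $1/5$ is the limit of the
methods involved. The point of the theorem is its dependence on $\sigma$.

The obvious way to restrict the difference is to apply Roth's theorem to the
intersection of $A$ with a translate of $S$. Because of Behrend's example, no
bound for $r_3(N)$ can make this work once $\log(1/\sigma)$ is much larger than
$(\log N)^{1/2}$. Theorem \ref{main} allows
$\log(1/\sigma)=(\log N)^{1-o(1)}$ whenever $\log(1/\alpha)=(\log N)^{o(1)}$.
When $\alpha$ is fixed there is also a soft argument: one finds a Hilbert cube in $S$
and applies the IP theorem of Furstenberg and Katznelson \cite{fk}. This handles
$|S|\geq N^{1-c(\alpha)}$, and so for fixed $\alpha$ it saves the factor $(\log\log N)^4$ in
\eqref{hyp}, but it requires $\alpha$ to be nearly constant\footnote{A random set
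of density $\exp(-(\log N)^{1/2})$ has no cube of dimension more than
$O(\log\log N)$, and the dimension needed is in general at least of order
$1/\alpha$.}.

The next result shows that \eqref{hyp} has the right shape. Its first part adapts
Behrend's construction, and its second part adapts the construction of induced
matchings by Fischer et al.\ \cite{flnrrs}.

\begin{theorem}\label{examples}
Let $N$ be sufficiently large. In each of the following cases there are sets
$A,S\subseteq[N]$ of the stated sizes such that no non-trivial three term
progression in $A$ has its common difference in $S-S$.
\begin{enumerate}
\item[(i)] For any $1/N\leq\alpha\leq(\log N)^{-100}$: $|A|\geq\alpha N$ and
$|S|=\sigma N$, where
\[
\log(1/\alpha)\,\log(1/\sigma)\ll\log N\log\log N.
\]
\item[(ii)] $|A|\geq N/16$ and $|S|\geq N^{1/(17\log\log N)}$.
\end{enumerate}
\end{theorem}

We fall short of the ideal statement, which would have $1$ in place of the
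exponent $5$ in \eqref{hyp}. That statement would show in particular that Behrend's exponent
$1/2$ is sharp. Nor do we determine the threshold for $|S|$ when $\alpha$ is fixed.

In outline, we count the configurations $y+s,\ y+s',\ y+2s'-s$ with $s,s'\in S$,
following the density increment strategy of Kelley and Meka in the Bohr set form
of \cite{bs1}. The difficulty is to pay for the sparsity of $S$ only once, so that
the ranks of our Bohr sets are linear in $\log(1/\sigma)$. For this we use two
different moments. A moment of order $\log(1/\alpha)$ is taken in $y$, and the result is
majorised by a positive definite function of $s'$. Only then is H\"older's
inequality used to forget that $s'\in S$. The condition $s\in S$ is removed
afterwards by sifting and almost-periodicity. Here we need an almost-periodicity
lemma that is nearly linear in the logarithms of both densities involved; we obtain one by
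iterating a recent argument of Fei \cite{fei}.

\section{Notation}

Throughout, $G$ is a finite abelian group of odd order, all implied constants
are absolute, and $\eta:=10^{-5}$. We use counting measure, so that
\[
f*h(x):=\sum_y f(y)h(x-y),\qquad \widehat f(\gamma):=\sum_x f(x)\gamma(x),\qquad
\|f\|_1:=\sum_x|f(x)|.
\]
A \emph{measure} is a non-negative function with sum $1$, and $\mu_X:=1_X/|X|$.
We write $\tau_tf(x):=f(x-t)$, $kX$ for the $k$-fold sumset, and
$2\cdot X:=\{2x:x\in X\}$. Shannon entropy and mutual information are denoted by
$\Ent$ and $\Inf$.

The \emph{Bohr set} with non-empty frequency set $\Gamma\subseteq\widehat G$ and
radius $0<\rho\leq1/2$ is
\[
B:=\{x\in G:\ \|\arg\gamma(x)/2\pi\|_\T<\rho\ \text{ for all }\gamma\in\Gamma\},
\]
where $\|\cdot\|_\T$ is the distance to the nearest integer. Its \emph{rank} is
$d:=|\Gamma|$, and $B_{(\delta)}$ is its dilate of radius $\delta\rho$. It is
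\emph{regular} if
\[
\bigl||B_{(1+\delta)}|-|B|\bigr|\leq100d|\delta||B|\qquad\text{whenever }
|\delta|\leq1/100d.
\]
We need two standard facts (see \cite{bourgain} and \cite[\S4.4]{tv}): we have
$|B|\geq\rho^d|G|$, and $B_{(\delta)}$ is regular for some $\delta\in[1/2,1]$.

A \emph{narrowing} of a regular Bohr set $B$ is a regular dilate
$B'=B_{(\delta)}$ with $\eta/2000d\leq\delta\leq\eta/1000d$. It satisfies
$|B+10B'|\leq(1+\eta)|B|$. A \emph{refinement} of $B$ is a regular Bohr set whose
frequency set contains $\Gamma$ and whose radius is at most $\rho$. As $|G|$ is
odd, if $B$ is regular then $2\cdot B$ is a regular Bohr set of the same rank and radius.

Finally, we write $\Phi\preceq H$ if $|\widehat\Phi|\leq\widehat H$ everywhere,
and call $H$ \emph{positive definite} if $\widehat H\geq0$. Both notions are
preserved by sums and products. Suppose that $D'=-D'$ and $|D+2D'|\leq2|D|$. Then
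$\mu_D\leq2\mu_{D+2D'}*\mu_{D'}*\mu_{D'}$ pointwise. So if $\Phi\geq0$ and
$\Phi\preceq H$, then Parseval's identity gives, for any measure $\pi$,
\begin{equation}\label{compare}
\sum_t\pi*\mu_D(t)\,\Phi(t)\ \leq\ 2\sum_t\mu_{D'}*\mu_{D'}(t)\,H(t).
\end{equation}

\section{Proof of Theorem \ref{main}}

We shall prove a counting version. For non-empty $A,S\subseteq G$, let
\[
\Lambda(A,S):=\E_{x\in G}\,\E_{s,s'\in S}\,1_A(x)1_A(x+s'-s)1_A(x+2s'-2s).
\]

\begin{theorem}\label{counting}
Let $A,S\subseteq G$ have densities $\alpha,\sigma>0$, and put
\[
L:=\log(3/\alpha),\qquad P:=\log(3/\sigma),\qquad\ell:=\log(3LP).
\]
Then $\Lambda(A,S)\geq\exp(-O(L^5P\ell^4))$.
\end{theorem}

To deduce Theorem \ref{main}, view $A$ and $S$ in $G=\Z/(2N+1)\Z$. This divides
the densities by at most $3$, and every configuration counted by $\Lambda(A,S)$ is
a progression of integers with difference $s'-s$. If all of them are trivial, then
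$\Lambda(A,S)\leq1/|S|$, whence $\log N\ll L^5P\ell^4$. Since $\ell\ll\log\log N$,
this contradicts \eqref{hyp} when $c$ is small.

It is enough to prove Theorem \ref{counting} when
\begin{equation}\label{cases}
S=G\qquad\text{or}\qquad P\geq L.
\end{equation}
Indeed, if $P<L$ then $\sigma>\alpha$, and so $A\cap(S+w)$ has density at least
$\alpha^2/2$ for at least $\alpha^2|G|/2$ values of $w$. By the case $S=G$, each of
these sets contains $x,x+e,x+2e$ for at least $\exp(-O(L^5\ell^4))|G|^2$ pairs
$(x,e)$. The injection $(w,x,e)\mapsto(x,x-w,x+e-w)$ then supplies enough triples
$(x,s,s')$.

\begin{proposition}\label{increment}
There is an absolute constant $C$ for which the following holds. Assume
\eqref{cases}. Let $B$ be a regular Bohr set of rank $d$ and radius $\rho$, let
$B_1$ be a narrowing of $B$, and suppose that $A$ has density $a\geq\alpha$ on a
translate of $B$. Then either
\begin{equation}\label{many}
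\Lambda(A,S)\geq\tfrac14\alpha^3(|B_1|/|G|)^3,
\end{equation}
or $A$ has density more than $(1+\eta)a$ on a translate of a regular Bohr set of
rank at most $d+CL^3P\ell^3$ and radius at least $\rho(3dLP)^{-C}$.
\end{proposition}

Start from $B=G$, a regular Bohr set of rank $1$ and radius $1/2$. The second
alternative can occur only $O(L)$ times in succession. We therefore reach
\eqref{many} with $B_1$ of rank $O(L^4P\ell^3)$ and radius at least
$\exp(-O(L\ell))$, and Theorem \ref{counting} follows.

The proposition rests on two lemmas, whose proofs are deferred to the end of the
section. Call a measure $\nu$ \emph{$(K,B)$-flat} if
\[
\|\nu\|_\infty\,|\supp\nu+B|\leq e^K.
\]
The first lemma is our almost-periodicity result.

\begin{lemma}\label{periods}
Let $B$ be a regular Bohr set of rank $d$ and radius $\rho$, let $K,q\geq1$, and
let $\nu$ be a $(K,B)$-flat measure. Then there are a measure $\omega$ supported
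on $B$ and a refinement $B'$ of $B$, of rank at most $d+O(Kq\log^3(3K))$ and
radius at least $\rho(3dKq)^{-O(1)}$, such that
\[
\|h*\nu-h*\nu*\omega*\mu_{B'}\|_1\leq\eta
\]
for every $(q,B)$-flat measure $h$.
\end{lemma}

The second lemma replaces an average over a sparse set by an average over a Bohr set,
for many functions at once.

\begin{lemma}\label{transfer}
Let $B$ be a regular Bohr set of rank $d$ and radius $\rho$, let $K\geq L\geq1$,
and let $X\subseteq B$ have $|X|\geq e^{-K}|B|$. Let $n\geq10^5$ be an integer, and
let $w>0$ and $c\geq1$. Suppose that $f_t:G\to[0,e^{2L}]$ are functions, indexed by
a finite probability space, each of which satisfies
\[
|\supp f_t+B|\leq2w\qquad\text{and}\qquad\sum_y(f_t*\mu_X(y))^n\geq c^nw.
\]
Then there is a refinement $B'$ of $B$, of rank at most $d+O(n^2LK\log^3(nK))$ and
radius at least $\rho(dnK)^{-O(1)}$, such that for a set of $t$ of probability at
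least $e^{-O(nL)}$ we have
\[
\sum_y(f_t*\mu_{B'}(y))^M\geq e^{-O(nL)}(0.999c)^Mw\qquad\text{for all }M\geq1.
\]
In particular, $\|f_t*\mu_{B'}\|_\infty\geq0.999c$ for these $t$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{increment}]
Translating $A$ or $S$ does not change $\Lambda(A,S)$. We may therefore assume that
$|A\cap B|=a|B|$ and, by averaging, that $S_1:=S\cap B_1$ has
$|S_1|\geq\sigma|B_1|$. Let $B_2$ be a narrowing of $B_1$, and put
\[
B^+:=B+10B_1,\qquad g:=a^{-1}1_{A\cap B},\qquad\Av_y:=\frac1{|B|}\sum_{y\in G}.
\]
Thus $|B^+|\leq(1+\eta)|B|$ and $\Av g=1$. In this proof $s$ and $s'$ are always
uniform on $S_1$.

Suppose that both alternatives fail. Then
\begin{equation}\label{noinc}
\|g*\mu_{B^*}\|_\infty\leq1+\eta
\end{equation}
for every regular Bohr set $B^*$ with rank and radius as in the statement. All the
Bohr sets below are of this kind, provided $C$ is large enough. Set
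\[
F(y,z):=\E_s\,g(y+s)g(z-s).
\]
The points $y+s,\ y+s',\ y+2s'-s$ form a progression with difference $s'-s$, and
$|S_1|/|S|\geq|B_1|/|G|$. So the failure of \eqref{many} gives
\begin{equation}\label{few}
\Av_y\E_{s'}\,g(y+s')F(y,y+2s')\leq1/4.
\end{equation}

\medskip
\emph{Step 1: most degrees are close to $1$.}
Define
\begin{align*}
u(y)&:=\E_s\,g(y+s),& Y&:=\{y:|u(y)-1|\leq10^{-3}\},\\
v(z)&:=\E_s\,g(z-s),& Z&:=\{z:|v(z)-1|\leq10^{-3}\}.
\end{align*}
The measure $\mu_{S_1}$ is $(P,B_2)$-flat, and $g/|B|$ is $(L,B_2)$-flat. By Lemma
\ref{periods} and \eqref{noinc} there is a function $v'$, supported on $B^+$, with
\[
\Av|v-v'|\leq\eta,\qquad\Av v'=1,\qquad0\leq v'\leq1+\eta.
\]
These properties give $\Av|v'-1_{B^+}|\leq4\eta$, and so
$\Av|v-1_{B^+}|\leq5\eta$. Now $v$ is supported on $B^+$, and $v\leq1001|v-1|$
outside $Z$. The same reasoning applies to $u$ after reflecting $g$. Hence
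\begin{equation}\label{degrees}
\Av(u1_{G\setminus Y})\leq1/8\qquad\text{and}\qquad\Av(v1_{G\setminus Z})\leq1/8.
\end{equation}

\medskip
\emph{Step 2: removing the condition $s'\in S$.}
Give the pair $(y,s')\in G\times S_1$ the probability $g(y+s')/(|B||S_1|)$. Then
$y$ has law $u/|B|$, and $z:=y+2s'$ has law $v/|B|$. By \eqref{few} and
\eqref{degrees}, with probability at least $1/4$ we have
\begin{equation}\label{event}
y\in Y,\qquad z\in Z,\qquad F(y,z)\leq1/2.
\end{equation}
Put
\[
U(y,s):=1_Y(y)\Bigl(\frac{g(y+s)}{u(y)}-1\Bigr),\qquad
V(z,s):=1_Z(z)\Bigl(\frac{g(z-s)}{v(z)}-1\Bigr),
\]
these being zero off $Y$ and $Z$ respectively. When \eqref{event} holds, we have
\[
\E_s\,U(y,s)V(z,s)=\frac{F(y,z)}{u(y)v(z)}-1\leq-\frac14.
\]
Choose the parameters
\[
k:=2\lceil10^3L\rceil,\qquad m:=\lceil2P/k\rceil,\qquad n:=64k,
\]
and consider the non-negative function
\[
\Phi(t):=\Av_y\bigl(\E_s\,U(y,s)V(y+t,s)\bigr)^k.
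\]
Since $g\leq1/a$, we have $\E_{s'}\Phi(2s')\geq(a/4)4^{-k}\geq8^{-k}$. By Jensen's
inequality,
\begin{equation}\label{Philarge}
\E_{t\in2\cdot B_1}\Phi(t)^m\geq\sigma8^{-km}.
\end{equation}

For $j\geq0$ let
\[
H_j(t):=\Av_y1_Y(y)1_Y(y+t)\bigl(\E_s\,U(y,s)U(y+t,s)\bigr)^j,
\]
and define $H_j'$ in the same way from $Z$ and $V$. On expanding the power, $H_j$
becomes an average over $s_1,\dots,s_j$ of the autocorrelations of the functions
$1_Y\prod_iU(\cdot,s_i)$. So $H_j$ is positive definite, as is $H_j'$. Similarly,
$\Phi$ is the average of the correlations of $\prod_{i\leq k}U(\cdot,s_i)$ with
$\prod_{i\leq k}V(\cdot,s_i)$. The inequality $|xy|\leq(|x|^2+|y|^2)/2$, applied to the
Fourier coefficients, therefore shows that $\Phi\preceq(H_k+H_k')/2$.

Let $\lambda:=\mu_{2\cdot B_2}*\mu_{2\cdot B_2}$. Apply \eqref{compare} to
$\Phi^m\preceq((H_k+H_k')/2)^m$, with $D=2\cdot B_1$, $D'=2\cdot B_2$ and $\pi=1_{\{0\}}$. Since
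$H_k,H_k'\geq0$, convexity and \eqref{Philarge} give
\[
\E_{t\sim\lambda}H_k(t)^m\geq(\sigma/2)8^{-km}\geq16^{-km},
\]
or else the same bound for $H_k'$. In the first case put $X:=-S_1$, and in the second
put $X:=S_1$. The two cases are symmetric, and we treat the first.

Every product of the $H_j$ is positive definite, and so has non-negative mean with
respect to $\lambda$. Consequently
\[
\E_{t\sim\lambda}\Bigl(\sum_{j=0}^n\binom njH_j(t)\Bigr)^m
\geq\binom nk^m16^{-km}\geq4^{km}\geq1.02^{nm}.
\]
Now put $f_t(x):=g(x)g(x+t)$. For $y,y+t\in Y$ we have
\[
1+\E_s\,U(y,s)U(y+t,s)=\frac{f_t*\mu_X(y)}{u(y)u(y+t)},
\]
and the denominator is at least $0.998$. By the binomial theorem we conclude that
\begin{equation}\label{Psilarge}
\E_{t\sim\lambda}\Psi(t)^m\geq1.017^{nm},\qquad\text{where}\quad
\Psi(t):=\Av_y(f_t*\mu_X(y))^n.
\end{equation}

\medskip
\emph{Step 3: removing the condition $s\in S$.}
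We claim that there are an integer $M$, with $10^5\leq M\ll LP$, and a refinement
$B'$ of $B_1$, of rank $d'\leq d+O(L^3P\ell^3)$ and radius at least
$\rho(3dLP)^{-O(1)}$, such that
\begin{equation}\label{Hlarge}
\E_{t\sim\lambda}H(t)\geq1.01^M,\qquad\text{where}\quad
H(t):=\Av_y(f_t*\mu_{B'}(y))^M.
\end{equation}
If $S=G$, then $X=B_1$ and $m=1$, so we may take $B'=B_1$ and $M=n$.

Otherwise $P\geq L$, and so $nm\ll P$. As $\Psi\leq2e^{2Ln}$, it follows from
\eqref{Psilarge} that the set $T:=\{t:\Psi(t)\geq1.016^n\}$ has
$\lambda(T)\geq e^{-O(LP)}$. Apply Lemma \ref{transfer} to the Bohr set $B_1$ and the
functions $f_t$, with $t$ distributed as $\lambda$ conditioned on $T$, and with $K=P$,
$w=|B|$ and $c=1.016$. Since $n\ll L$, we obtain $B'$ with the required rank and
radius such that, for every $M$,
\[
\E_{t\sim\lambda}\Av_y(f_t*\mu_{B'}(y))^M\geq e^{-O(LP)}1.014^M.
\]
Taking $M$ to be about a large constant multiple of $LP$ proves the claim.

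\medskip
\emph{Step 4: the density increment.}
Let $\rho'$ be the smaller of the radii of $B'$ and $B_2$. Choose a regular dilate
$B_3$ of $B'$ with radius between $\eta\rho'/2000d'$ and $\eta\rho'/1000d'$, and set
$B'':=2\cdot B_3$. By regularity,
\[
|2\cdot B_2+2B''|\leq2|B_2|\qquad\text{and}\qquad|B'+2B''|\leq2|B'|.
\]
The function $H$ is non-negative, and expanding the $M$th power shows that it is
positive definite. So \eqref{compare} and \eqref{Hlarge} give
$\E_{t,t'\in B''}H(t'-t)\geq1.01^M/2$. Moreover
\[
H(t'-t)=\Av_y\bigl(\E_{b\in B'}\,g(y+b+t)g(y+b+t')\bigr)^M,
\]
and only $y\in B^+$ contribute. We may thus fix $y$ so that the moments
\[
W_j:=\E_{t,t'\in B''}\bigl(\E_{b\in B'}\,g(y+b+t)g(y+b+t')\bigr)^j
\]
satisfy $W_M\geq1.01^M/4\geq1.008^M$. By H\"older's inequality,
$W_{M+1}\geq1.008\,W_M$.

We now sift, as in \cite{km}. For $\mathbf b$ uniform in $(B')^M$, let
\begin{gather*}
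X_{\mathbf b}:=\{t\in B'':g(y+b_i+t)\neq0\text{ for all }i\},\qquad
x_{\mathbf b}:=a^{-M}|X_{\mathbf b}|/|B''|,\\
e_{\mathbf b}:=\E_{b\in B'}\bigl(\E_{t\in X_{\mathbf b}}\,g(y+b+t)\bigr)^2\leq a^{-2},
\end{gather*}
with $e_{\mathbf b}:=0$ if $X_{\mathbf b}$ is empty. Then $W_M=\E\,x_{\mathbf b}^2$ and
$W_{M+1}=\E\,x_{\mathbf b}^2e_{\mathbf b}$. Those $\mathbf b$ with
$x_{\mathbf b}<a/100$ contribute at most $10^{-4}\leq10^{-4}W_M$ to $W_{M+1}$. Hence
there is some $\mathbf b$ with $e_{\mathbf b}\geq1.007$ and
\[
|X_{\mathbf b}|\geq a^{M+1}|B''|/100\geq e^{-O(L^2P)}|B''|.
\]
Let $f(x):=g(y+x)1_{B'+B''}(x)$ and $n_0:=10^5$. By Jensen's inequality on $B'$,
\[
\sum_x(f*\mu_{-X_{\mathbf b}}(x))^{n_0}\geq1.007^{n_0/2}|B'|\geq1.003^{n_0}|B'|.
\]
Apply Lemma \ref{transfer} to the Bohr set $B''$ and the single function $f$, with
exponent $n_0$, $K=O(L^2P)$, $w=|B'|$ and $c=1.003$. It yields a regular Bohr set
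$B^*$, of rank at most $d+O(L^3P\ell^3)$ and radius at least $\rho(3dLP)^{-O(1)}$,
such that
\[
\|g*\mu_{B^*}\|_\infty\geq0.999\cdot1.003>1+\eta.
\]
This contradicts \eqref{noinc}.
\end{proof}

It remains to establish the two lemmas.

\begin{proof}[Proof of Lemma \ref{transfer}, given Lemma \ref{periods}]
Put $F_t:=f_t*\mu_X$ and $E_t:=\{y:F_t(y)\geq0.9999c\}$. The support of $F_t$ has at
most $2w$ elements, and $2\cdot0.9999^n\leq10^{-4}$. Therefore
\begin{equation}\label{offE}
\sum_{y\notin E_t}F_t(y)^n\leq10^{-4}\sum_yF_t(y)^n.
\end{equation}

Let $B_1$ be a narrowing of $B$, and $B_2$ a narrowing of $B_1$. Choose
$\theta\in B_1$ and $s_1,\dots,s_n\in X$ uniformly and independently, and let
$z:=(\theta-s_1,\dots,\theta-s_n)$. Conditionally on $z$, the point $\theta$ is uniform on
\[
X_z:=\{\theta\in B_1:\theta-z_i\in X\text{ for all }i\}.
\]
This set does not depend on $t$. There are at most $|B_1-B|^n\leq(2|B|)^n$
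possible values of $z$, and each has probability $|X_z|/(|B_1||X|^n)$. So, with
$\delta:=e^{-2nL}(2e^K)^{-n}/16$, we have
\begin{equation}\label{smallX}
\Pr(|X_z|<\delta|B_1|)\leq e^{-2nL}/16.
\end{equation}

Fix $t$ for the moment, and define $h_{t,z}(x):=\prod_if_t(x+z_i)$ and
\[
m_t(z):=\frac1w\sum_xh_{t,z}(x),\qquad
b_t(z):=\frac1w\sum_{y\notin E_t}h_{t,z}*\mu_{X_z}(y).
\]
Since $\E(h_{t,z}(x)\mid\theta)=F_t(x+\theta)^n$, we have
\[
\E\,m_t=\frac1w\sum_yF_t(y)^n\geq1,\qquad
\E\,b_t=\frac1w\sum_{y\notin E_t}F_t(y)^n.
\]
By \eqref{offE}, $\E(m_t-5000b_t)\geq1/2$. Say that $z$ is \emph{good} for $t$ if
$m_t(z)-5000b_t(z)\geq1/4$. As $m_t\leq2e^{2nL}$, this has probability at least
$e^{-2nL}/8$. In view of \eqref{smallX}, averaging over $t$ lets us fix one $z$ with
$|X_z|\geq\delta|B_1|$ which is good for a set of $t$ of probability at least
$e^{-2nL}/16$.

The measure $\mu_{X_z}$ is $(O(nK),B_2)$-flat. Apply Lemma \ref{periods} to it, with
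$q:=2nL+3$, to obtain $\omega$ and a Bohr set $B'$ with the required rank and radius.
Suppose that $z$ is good for $t$, and let $h$ be $h_{t,z}$ normalised to be a measure.
Then $h\leq4e^{2nL}/w$, so $h$ is $(q,B_2)$-flat. Also $h*\mu_{X_z}$ gives mass
$b_t(z)/m_t(z)\leq2\cdot10^{-4}$ to the complement of $E_t$. It follows that
$h*\mu_{X_z}*\omega*\mu_{B'}$ gives mass at least $0.9997$ to $E_t$, and so the mean of
$F_t$ with respect to this measure is at least $0.999c$. In other words,
\[
\sum_y\kappa(y)\,f_t*\mu_{B'}(y)\geq0.999c,\qquad\text{where}\quad
\kappa:=h*\mu_{X_z}*\omega*\mu_{-X}.
\]
As $\kappa$ is a measure bounded by $4e^{2nL}/w$, Jensen's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{periods}]
We smooth $\nu$ in stages. Each stage uses twice as many samples as the one before,
but the previous smoothing has halved our bound for the information carried by a sample.

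Let $\varepsilon:=\eta/10$, let $r$ be the least integer with
$2^{r-1}\geq K/\varepsilon^2$, and let $m:=\lceil2qr^2/\varepsilon^2\rceil$. Choose a
regular dilate $D=B_{(\delta)}$ with $2^{-r-2}\leq\delta\leq2^{-r-1}$, so that
$2^r(D-D)\subseteq B$. Let $\theta$ be uniform on $D$, and put $\nu_0:=\nu$.

At stage $i=0,\dots,r-1$ we take $2^im$ new independent samples $\xi$ with law $\nu_i$,
and record the values $\theta+\xi$. Let $O_i$ be the list of all values recorded so
far, let $\theta'$ be a conditionally independent copy of $\theta$ given $O_i$, and let
$\pi_i$ be the law of $\theta'-\theta$. This is a symmetric measure on $D-D$.

We shall take $\nu_{i+1}:=\nu_i*\pi_i^{*j_i}$ for some $0\leq j_i<2^i$, where the exponent
denotes a convolution power. For $0\leq j\leq2^i$, the measure $\nu_i*\pi_i^{*j}$ is
then bounded by $\|\nu\|_\infty$ and supported on $\supp\nu+B$. By flatness, the
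entropies of these measures lie in an interval of length $K$. We can therefore choose
$j_i$ so that
\begin{equation}\label{growth}
\Ent(\nu_{i+1}*\pi_i)-\Ent(\nu_{i+1})\leq2^{-i}K.
\end{equation}
At the end we have $\nu_r=\nu*\omega$ for a measure $\omega$ supported on $B$.

\medskip
\emph{The smoothing is harmless.} We claim that, for every $(q,B)$-flat $h$,
\begin{equation}\label{harmless}
\|h*\nu_{i+1}-h*\nu_i\|_1\leq(2q/m)^{1/2}\leq\varepsilon/r.
\end{equation}
This is a local form of Fei's martingale estimate \cite{fei}. Let $(\xi_l)$ be the
samples of stage $i$, let $t:=\theta'-\theta$, and let $\xi_l':=\xi_l-t$. As $(\theta',O_i)$
has the same law as $(\theta,O_i)$, the $\xi_l'$ are also independent with law $\nu_i$.

Take $j:=j_i$ independent copies $(t_u,(\xi_{u,l})_l,(\xi'_{u,l})_l)$ of these data, where
$1\leq u\leq j$. Take also an independent point $x_0$ with law $h$, and put
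$x_u:=x_{u-1}+t_u$. Given $\psi:G\to[0,1]$, define
\[
\varphi(x):=\sum_y\nu_i(y)\psi(x+y),\qquad
R:=\sum_{u=1}^j\bigl(\varphi(x_u)-\E_l\,\psi(x_u+\xi'_{u,l})\bigr).
\]
We have $x_u+\xi'_{u,l}=x_{u-1}+\xi_{u,l}$, and $x_{u-1}$ is independent of the $u$th
copy. Hence $\E R=\E\varphi(x_j)-\E\varphi(x_0)$.

For fixed $y\in G$, let $R_y$ be the same sum, formed along the path with steps $t_u$
that \emph{ends} at $y$. The $u$th point of this path depends only on the copies with
index greater than $u$. Given those copies, the $u$th summand is a centred average of
$2^im$ independent variables with values in $[0,1]$. So Hoeffding's lemma gives
$\E e^{\beta R_y}\leq e^{\beta^2/8m}$ for all real $\beta$.

Now $R=R_{x_j}$. Given all the copies, the law of $x_j$ is bounded by $\|h\|_\infty$ and
supported on $\supp h+B$. Therefore
\[
e^{\beta\E R}\leq\E e^{\beta R}\leq\|h\|_\infty\sum_{y\in\supp h+B}\E e^{\beta R_y}
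\leq e^{q+\beta^2/8m}.
\]
Taking $\beta=\pm(8mq)^{1/2}$ gives $|\E R|\leq(q/2m)^{1/2}$. As $\psi$ was arbitrary,
\eqref{harmless} follows. Summing over $i$, we obtain
\begin{equation}\label{total}
\|h*\nu-h*\nu_r\|_1\leq\varepsilon.
\end{equation}

\medskip
\emph{The samples carry little information.} Let $i\geq1$, let $\xi$ be a sample of stage
$i$, and let $\theta'$ be the copy made at stage $i-1$. Then
\[
\Ent(\theta+\xi\mid O_{i-1})=\Ent(\theta-\theta'+\xi\mid O_{i-1},\theta')
\leq\Ent(\nu_i*\pi_{i-1})\leq\Ent(\xi)+2^{1-i}K,
\]
by \eqref{growth}. Subadditivity of entropy now gives
$\Inf(\theta;O_i)-\Inf(\theta;O_{i-1})\leq2mK$. At stage $0$, flatness gives
$\Ent(\theta+\xi)\leq\Ent(\xi)+K$, so that $\Inf(\theta;O_0)\leq mK$. Writing
$O:=O_{r-1}$ and $\pi:=\pi_{r-1}$, we have shown that
\[
I:=\Inf(\theta;O)\leq2rmK\ll Kq\log^3(3K).
\]

\medskip
\emph{The Bohr set.} We next run a local version of Chang's argument \cite{chang}
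(compare \cite{sanders1}). Put $c_\gamma:=\E(\gamma(\theta)\mid O)$, so that
$\widehat\pi(\gamma)=\E|c_\gamma|^2$, and let
$\Delta:=\{\gamma:\widehat\pi(\gamma)\geq1/2\}$. Let $n:=\lceil8I\rceil+12$, and choose a
regular dilate $D'=D_{(\delta')}$ with $1/200dn\leq\delta'\leq1/100dn$. Then
\begin{equation}\label{dominate}
\mu_D\leq2\mu_{D+nD'}*\mu_{D'}^{*n}.
\end{equation}
Let $\Sigma:=\{\gamma:|\widehat{\mu_{D'}}(\gamma)|\geq1/2\}$. Call a set
$\Xi\subseteq\Delta$ \emph{independent} if no product
$\prod_{\gamma\in\Xi}\gamma^{e_\gamma}$, with exponents $e_\gamma\in\{0,\pm1\}$ not all
zero, lies in $\Sigma$.

Suppose that $\Xi$ is independent and has $n$ elements. For each value of $O$, consider
the Riesz product
\[
p(x):=\prod_{\gamma\in\Xi}\bigl(1+\tfrac12\operatorname{Re}(\overline{c_\gamma}\gamma(x))\bigr).
\]
Expanding it and using \eqref{dominate}, we get $\E_{x\in D}\,p(x)\leq2(1+(3/4)^n)\leq4$.
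On the other hand $\log(1+x)\geq x-x^2$ for $|x|\leq1/2$, so that
$\E(\log p(\theta)\mid O)\geq\frac14\sum_{\gamma\in\Xi}|c_\gamma|^2$. By the Gibbs
variational inequality, the relative entropy of the conditional law of $\theta$ with
respect to $\mu_D$ is at least $\frac14\sum_{\gamma\in\Xi}|c_\gamma|^2-\log4$.
Averaging over $O$ gives $I\geq n/8-\log4>I$, which is absurd.

A maximal independent set $\Xi$ therefore has fewer than $n$ elements. By maximality,
every member of $\Delta$ is an element of $\Sigma$ times a product
$\prod_{\gamma\in\Xi}\gamma^{e_\gamma}$ with $e_\gamma\in\{0,\pm1\}$. If $\gamma\in\Sigma$
and $x\in D'_{(\varepsilon/800d)}$, then regularity gives
\[
|\gamma(x)-1|\leq2\|\tau_x\mu_{D'}-\mu_{D'}\|_1\leq\varepsilon/2.
\]
Adjoin $\Xi$ to the frequency set of $B$. Let $B'$ be a regular Bohr set with these
frequencies, whose radius is between $\varepsilon/1600dn$ and $\varepsilon/800dn$ times that of
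$D'$. Then $B'$ has the required rank and radius, and
\begin{equation}\label{annihilate}
|\gamma(x)-1|\leq\varepsilon\qquad\text{for all }\gamma\in\Delta,\ x\in B'.
\end{equation}

\medskip
\emph{The measure $\nu_r$ is almost invariant.} Following \cite{hkl}, we pass to the square
root $\zeta:=\nu_r^{1/2}$, a unit vector in $\ell^2(G)$. The quantity
$\Ent(\nu_r*\pi)-\Ent(\nu_r)$ is the mean, over $t\sim\pi$, of the relative entropy of
$\tau_t\nu_r$ with respect to $\nu_r*\pi$. It is at most $\varepsilon^2$, by
\eqref{growth}. Relative entropy dominates the squared $\ell^2$ distance between square
roots, and $\zeta*\pi$ is the mean of the vectors $\tau_t\zeta$. Hence
\[
1-\|\zeta*\pi\|_2^2=\E_{t\sim\pi}\|\tau_t\zeta-\zeta*\pi\|_2^2
\leq\E_{t\sim\pi}\|\tau_t\zeta-(\nu_r*\pi)^{1/2}\|_2^2\leq\varepsilon^2.
\]
By Parseval's identity,
$|G|^{-1}\sum_{\gamma\notin\Delta}|\widehat\zeta(\gamma)|^2\leq4\varepsilon^2/3$. Together
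with \eqref{annihilate}, this gives $\|\tau_x\zeta-\zeta\|_2\leq3\varepsilon$ for
$x\in B'$. The Cauchy--Schwarz inequality then gives
$\|\tau_x\nu_r-\nu_r\|_1\leq6\varepsilon$, and so
$\|\nu_r-\nu_r*\mu_{B'}\|_1\leq6\varepsilon$. With \eqref{total}, this proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{examples}}

In each part we shall choose $k$ so that $Q:=\lfloor N^{1/k}\rfloor\geq100k$, which implies that
$Q^k\geq0.99N$. Identify the integers in $[0,Q^k)$ with their vectors of digits in base
$Q$, and write $|x|$ for the Euclidean norm of a vector. Put
\[
J:=\lfloor Q/10k\rfloor,\qquad\Omega:=\{J,\dots,Q-1-J\}^k.
\]
Then $\Omega\subseteq[N]$ and $|\Omega|\geq(1-1/5k)^kQ^k\geq3N/4$.

We shall take $A\subseteq\Omega$, and $S=S_0+1$ for a set of integers
$S_0\subseteq\{0,\dots,J\}^k$. Suppose that $y\in\Omega$, and that $e$ is the difference of
two vectors of $S_0$. There are no carries in forming $y+e$ and $y-e$, so the digit
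vectors of the corresponding progression satisfy
\begin{equation}\label{parallelogram}
|y+e|^2+|y-e|^2-2|y|^2=2|e|^2.
\end{equation}

For (i), let $k:=\lceil4\log N/\log(1/\alpha)\rceil$. Then
$k\leq5\log N/\log(1/\alpha)\leq\log N$ and $\alpha^{-1/5}-1\leq Q\leq\alpha^{-1/4}$. In
particular $Q\geq100k$. Let $A$ be the largest level set of $|x|^2$ in $\Omega$, so that
$|A|\geq3N/4kQ^2\geq\alpha N$. Let $S_0:=\{0,\dots,J\}^k$, so that
$\sigma\geq0.99(10k)^{-k}$; this gives the stated bound. If $y$ and $y\pm e$ lie in $A$,
then \eqref{parallelogram} forces $e=0$.

For (ii), let $k:=\lfloor\log N/(2\log\log N)\rfloor$. A Hamming ball of radius $k/4$
occupies a proportion at most $e^{-k/8}$ of $\{0,1\}^k$. So we may greedily choose
$S_0\subseteq\{0,1\}^k$, of size at least $e^{k/8}\geq N^{1/(17\log\log N)}$, whose elements
differ pairwise in at least $k/4$ places. Divide $\mathbb R/\Z$ into twelve equal half-open
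arcs, and let $A$ consist of those $x\in\Omega$ for which $|x|^2/3k$ lies in the most
popular arc. Then $|A|\geq N/16$. If $y$ and $y\pm e$ lie in $A$, then
\eqref{parallelogram} gives $\|2|e|^2/3k\|_\T<1/6$. For $e\neq0$, however,
$2|e|^2/3k$ lies in $[1/6,2/3]$. Hence $e=0$. \qed

\section{Acknowledgments}

Several of the tools above are borrowed. H\"older lifting, the use of positive
definiteness to turn a deviation into a surplus, and sifting are due to Kelley and Meka
\cite{km}; the comparison \eqref{compare} is modelled on \cite{bs1}. Lemma \ref{periods}
combines the sampling method of Croot and Sisask \cite{cs-ap}, Fei's resampling
distribution and martingale estimate \cite{fei}, and the square root device of Hosseini,
Kelley and Lovett \cite{hkl}. Feeding slow growth back into the sampling is an idea of
Konyagin (see \cite{sanders2}), and entropy growth was used to produce Bohr sets by
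Raghavan \cite{rag2}.

\end{document}
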